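# The concordance classification of knots through nine crossings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We complete the classification of the subgroup of the knot concordance group generated by prime knots with at most nine crossings. It is $\mathbb Z^{69}\oplus\mathbb Z_2^{7}$ in both the smooth and the topological category. This answers a question of Collins, Kirk and Livingston. The main tool is a theorem showing that Casson–Gordon signatures can only cancel in pairs. It also implies that Levine's homomorphism does not split.

## 1. Introduction

Let $\mathcal C$ and $\mathcal C^{\rm top}$ be the smooth and locally flat concordance groups, and let $\mathcal G$ be the algebraic concordance group. Write $K^r$ for the reverse of $K$.

### Previous results

Collins, Kirk and Livingston [CKL] proved that the prime knots with at most eight crossings generate a subgroup $\mathbb Z^{23}\oplus\mathbb Z_2^7$ of $\mathcal C$.

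For nine crossings, let $\mathcal F$ be the free abelian group on the 84 tabulated prime knots with at most nine crossings together with $8_{17}^r,9_{32}^r,9_{33}^r$. We use the mirror conventions of [CKL]. Let $R\subset\mathcal F$ be generated by

$$6_1,\ 8_8,\ 8_9,\ 8_{20},\ 9_{27},\ 9_{41},\ 9_{46},\ 8_{10}+3_1,\ 8_{11}-3_1,\ 9_{24}-4_1,\ 9_{37}-4_1$$

and by twice each of $4_1,\ 6_3,\ 8_3,\ 8_{12},\ 8_{17},\ 8_{17}^r,\ 8_{18}$. All elements of $R$ are smoothly slice, and $\mathcal F/R\cong\mathbb Z^{69}\oplus\mathbb Z_2^7$. Put

$$J_1=9_2-7_4,\quad J_2=8_{21}-8_{18}-3_1,\quad J_3=9_{23}-9_2-3_1,$$
$$J_4=9_{32}^r-9_{32},\quad J_5=9_{40}-8_{18}-4_1-3_1 .$$

The best previous result I know of is the following.

**Collins's reduction** ([Co]; [CKL, Appendix]). *Every element of the kernel of $\mathcal F\to\mathcal C^{\rm top}$ is congruent modulo $R$ to some $2a_1J_1+a_2J_2+a_3J_3+a_4J_4+a_5J_5$.*

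The paper [CKL] reports that each $J_i$ has infinite order, and ends by asking which of these combinations are slice. In the smooth category, Lisca's work on sums of two-bridge knots [Lis] applies to $J_1$ and $J_3$. It does not cover $8_{21}$, $9_{32}$ or $9_{40}$.

### New results

**Theorem A.** *The classes $3_1,\ 7_4,\ 8_{21},\ 9_2,\ 9_{23},\ 9_{40}$ and $9_{32}-9_{32}^r$ are linearly independent in $\mathcal C^{\rm top}$. Hence so are $J_1,\dots,J_5$.*

**Theorem B.** *The maps $\mathcal F\to\mathcal C$ and $\mathcal F\to\mathcal C^{\rm top}$ both have kernel $R$. Thus the prime knots with at most nine crossings generate a subgroup $\mathbb Z^{69}\oplus\mathbb Z_2^7$ of either group. A linear combination of them is topologically slice if and only if it is smoothly slice.*

The method also gives results with no bound on the crossing number. Let $v_p$ denote the $p$-adic valuation.

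**Theorem C.**

1. *For each prime $p\equiv3\pmod 4$ there is a homomorphism $\nu_p:\mathcal C^{\rm top}\to\mathbb Z$ with $\nu_p(K)\equiv v_p(\det K)\pmod 2$. Hence the determinant of a knot of finite concordance order is a sum of two squares.*
2. *Levine's surjections $\mathcal C\to\mathcal G$ and $\mathcal C^{\rm top}\to\mathcal G$ do not split.*
3. *$\mathcal C^{\rm top}$ has a direct summand $\mathbb Z^\infty$ consisting of algebraically slice classes.*

Livingston and Naik [LN1, LN2] proved that $K$ has infinite order when $p\equiv 3\pmod 4$, $v_p(\det K)$ is odd, and the $p$-part of the homology of the double branched cover is *cyclic*. They excluded order four when the 3-part is $\mathbb Z_3\oplus\mathbb Z_{3^{2i}}$ [LN3]. Part 1 removes every hypothesis on the group structure. Smooth analogues of part 3 are due to Livingston [Liv] in rank one and Hom [Ho] in infinite rank; their invariants are not topological.

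Theorem B uses Collins's reduction, which is computer assisted and which I quote without reproving. Theorems A and C do not use it, and their calculations can be checked by hand.

## 2. Cancellation in pairs

Fix an odd prime $p$ and an integer $\kappa$ prime to $p$. A *weighted form* $T=(H,\lambda,f)$ consists of a finite abelian $p$-group $H$, a nonsingular symmetric pairing $\lambda:H\times H\to\mathbb Q/\mathbb Z$, and a function $f:H\to\mathbb Q$ with

$$f(0)=0,\qquad f(x)\equiv\kappa\,\lambda(x,x)\pmod{\mathbb Z}.\tag{1}$$

In an orthogonal sum the functions are added, and $-T=(H,-\lambda,-f)$. A *null metabolizer* is a subgroup $M=M^\perp$ on which $f$ vanishes. We call $T$ *null* if it has one. Packaging Casson–Gordon invariants in this way goes back to Gilmer [Gi].

### Blocks

Write $e(s)=e^{2\pi i s}$. The function $f$ has a unique Fourier expansion

$$f(x)=c_0+\sum_{y\in X}c_y\,e(\lambda(x,y)),\qquad X\subset H\setminus\{0\},\quad c_y\ne0\ \text{ for } y\in X .$$

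**Lemma 1.** *The set $X$ generates $H$.*

*Proof.* If $z$ is orthogonal to $X$, then $f(x+z)=f(x)$ for all $x$, and $f(z)=0$. By (1), $2\kappa\lambda(x,z)=0$ for all $x$. Hence $z=0$. ∎

Join $y,z\in X$ by an edge when $\lambda(y,z)\neq0$, allowing loops. By Lemma 1 every vertex has a neighbour. Let $X_1,\dots,X_k$ be the components of this graph, and let $B_i$ be the subgroup generated by $X_i$.

The $B_i$ are mutually orthogonal and generate $H$. Since $\lambda$ is nonsingular, $H=\bigoplus B_i$ and $\lambda$ is nonsingular on each $B_i$. Since $f(x)=\sum_{y\in X} c_y(e(\lambda(x,y))-1)$, we have $f(\sum x_i)=\sum f(x_i)$ for $x_i\in B_i$.

So $T$ is the orthogonal sum of the weighted forms $B_i$, which we call its *blocks*. The blocks of $T\oplus U$ are those of $T$ together with those of $U$. A nonzero cyclic weighted form is a single block.

**Theorem 2 (cancellation in pairs).** *Let $M$ be a null metabolizer of $T$ with $M\cap B_i=0$ for every block $B_i$. Then there is a fixed-point-free involution $i\mapsto i^*$ such that $M\cap(B_i\oplus B_{i^*})$ is the graph of an isomorphism of weighted forms $B_i\to-B_{i^*}$.*

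*Proof.* Call distinct $y,y'\in X$ *partners* if $y-y'\in M$. Partners lie in different blocks, because $M\cap B_i=0$.

Two elements of $H$ define the same character of $M$ exactly when they differ by an element of $M^\perp=M$. Each $y\in X$ defines a nontrivial character of $M$, since $y\notin M$. Restrict the Fourier expansion to $M$, where $f=0$. Linear independence of characters shows that every $y\in X$ has a partner.

Let $y,z\in X_i$ be adjacent, with any partners $y',z'$. Both partners are orthogonal to $B_i$, so

$$0=\lambda(y-y',z-z')=\lambda(y,z)+\lambda(y',z').$$

Thus $y'$ and $z'$ are adjacent. Since $X_i$ is connected and every vertex has a neighbour, all partners of all elements of $X_i$ lie in one component $X_{i^*}\neq X_i$. Partnership is symmetric, so $i^{**}=i$.

The group $M\cap(B_i\oplus B_{i^*})$ contains all these differences $y-y'$, so it projects onto both factors. It meets both factors trivially, so it is the graph of a group isomorphism. This isomorphism negates $\lambda$ and $f$, because both vanish on $M$. ∎

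This use of characters parallels Ward and Wood's proof of the MacWilliams equivalence theorem for codes [WW].

### Homomorphisms

Call a subgroup $N\subset H$ *removable* if $N\subset N^\perp$ and $f(x+n)=f(x)$ for all $x\in N^\perp$ and $n\in N$. Then $N^\perp/N$ inherits a weighted form. Repeat this operation until no nonzero removable subgroup remains. We call the result a *reduction* of $T$. A subgroup removable in an orthogonal summand is removable in the whole form.

**Lemma 3.** *If $T_1\oplus\dots\oplus T_k$ is null and $T_i'$ is a reduction of $T_i$, then the blocks of $T_1'\oplus\dots\oplus T_k'$ can be partitioned into pairs of the form $B,-B$.*

*Proof.* Let $M$ be a null metabolizer and $N$ a removable subgroup. Then $f$ vanishes on $(M\cap N^\perp)+N$, and

$$\big((M\cap N^\perp)+N\big)^\perp=(M+N)\cap N^\perp=(M\cap N^\perp)+N.$$

So $N^\perp/N$ is null. By induction, $\bigoplus T_i'$ has a null metabolizer $M'$.

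Let $B$ be one of its blocks, let $\pi$ be the projection to $B$, and put $N=M'\cap B$. Inside $B$ we have $\pi(M')^\perp=N$, so $\pi(M')=N^\perp$. For $m\in M'$ and $n\in N$,

$$f(\pi m+n)-f(\pi m)=f(m+n)-f(m)=0.$$

Hence $N$ is removable in $B$, and therefore in the form $T_i'$ containing $B$. So $N=0$, and Theorem 2 applies. ∎

For a block $B\not\cong-B$, let $\nu_B(T)$ be the number of blocks isomorphic to $B$ in a reduction of $T$, minus the number isomorphic to $-B$.

**Corollary 4.** *The integer $\nu_B(T)$ is well defined, additive, and zero on null forms.*

*Proof.* The diagonal is a null metabolizer of $T\oplus-T$. Apply Lemma 3 to $T\oplus-T$, to $T\oplus U\oplus-(T\oplus U)$, and to a null $T$. ∎

## 3. Casson–Gordon invariants and Theorem C

From now on "slice" means topologically slice. Let $\Sigma_n(K)$ be the $n$-fold branched cover, with $n=2$ or $4$. Let $\chi:H_1(\Sigma_n(K))\to\mathbb Z_d$, where $d$ is a power of an odd prime $p$, and put $\zeta_d=e(1/d)$.

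We use the Casson–Gordon invariant $\tau(K,\chi)\in W(\mathbb Q(\zeta_d)(t))\otimes\mathbb Z[1/p]$ and the twisted Alexander polynomial $\Delta_{K,\chi}$. The latter is the order of the first homology of the $n$-fold cyclic cover of the exterior, with twisted coefficients $\mathbb Q(\zeta_d)[t^{\pm1}]$.

The *conjugate* of $g(t)$ is $\bar g(t^{-1})$, and $\doteq$ denotes equality up to units. A *norm* means a unit times $(t-1)^k g(t)\bar g(t^{-1})$. We use the following standard facts, which hold in the locally flat category by [FQ].

* **(F1)** Under connected sum, $\tau$ is additive [Gi, Lit], and $\Delta_{K,\chi}$ is multiplicative up to powers of $t-1$ [KL2].
* **(F2)** If $K$ is slice, the linking form of $\Sigma_n(K)$ has a deck-invariant metabolizer $M$ such that $\tau(K,\chi)=0$ and $\Delta_{K,\chi}$ is a norm for all $\chi$ vanishing on $M$ [CG, KL1].
* **(F3)** Modulo norms, $\Delta_{K,\chi}$ is the discriminant of $\tau(K,\chi)$ [KL1].
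* **(F4)** We have $\Delta_{K,0}(t^n)\doteq\prod_{i=0}^{n-1}\Delta_K(\zeta_n^it)$. For $\chi\ne0$, the polynomial $\Delta_{K,\chi}$ is nonzero, self-conjugate up to units, and divisible by $t-1$ [KL1, HKL]. Its degree is at most $2\operatorname{genus}(K)-1$ [FK].

For $n=2$, let $H$ be the $p$-part of $H_1(\Sigma_2(K))$, with linking form $\lambda$. Identify $x\in H$ with the character $\lambda(x,\cdot)$. Let $f(x)=\sigma_1\tau(K,x)$ be the averaged signature at $t=1$.

* **(F5)** Condition (1) holds for a universal $\kappa$ prime to $p$ [LN1, LN2]; see [LN3, §2].

The reason for the congruence is as follows. Modulo $\mathbb Z$, the signature and the self-linking are both homomorphisms on the bordism group $\Omega_3(\mathbb Z_d\times\mathbb Z)\cong\mathbb Z_d$. On the generator $L(d,1)$ they equal $\pm2/d$ and $\pm1/d$. This gives $\kappa=\pm2$. The constant is written as $1$ in [LN3], but its value plays no role here.

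Thus $T_p(K)=(H,\lambda,f)$ is a weighted form. It is additive under connected sum and null for slice knots. By Corollary 4, each $K\mapsto\nu_B(T_p(K))$ is a homomorphism $\mathcal C^{\rm top}\to\mathbb Z$.

**Proof of Theorem C.** (1) For $p\equiv3\pmod4$, the Witt group of linking forms on $p$-groups is $\mathbb Z_4$. The parity of a class is that of $\log_p|H|$. So a block with $\log_p|B|$ odd is not isomorphic to $-B$.

Choose one isomorphism class from each such pair $\{B,-B\}$, and let $\nu_p$ be the sum of the corresponding homomorphisms $\nu_B$. This sum is finite on each knot. Reduction divides $|H|$ by a square, so $\nu_p(K)\equiv v_p(\det K)\pmod 2$. A knot of finite order has every $\nu_p$ equal to zero, so its determinant is a sum of two squares.

(2) The knot $7_7$ has algebraic order four and determinant 21. Any knot algebraically concordant to it has $v_3(\det)$ odd, and so has infinite order by (1). Hence there is no section.

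(3) For each prime $p=4k-1$, take a knot $K_p$ with Seifert matrix $\begin{pmatrix}1&1\\0&k\end{pmatrix}$. Then $H_1(\Sigma_2(K_p))=\mathbb Z_p$ is generated by a lift $\eta$ of the meridian of one of the two bands. Tie a trefoil into that band to get a knot $K_p'$ with the same Seifert matrix.

By Litherland's satellite formula [Lit], this changes $f(x)$ by twice the Levine–Tristram signature of the trefoil at $e(\lambda(x,\eta))$. These changes all have the same sign and are not all zero. So $\sum_x f(x)$ changes, and $T_p(K_p')\not\cong T_p(K_p)$. Also $T_p(K'_p)\not\cong-T_p(K_p)$, because $-1$ is not a square modulo $p$.

The homomorphisms $\nu_{T_p(K_p)}$ therefore define a map $\mathcal C^{\rm top}\to\bigoplus_p\mathbb Z$ that sends the algebraically slice classes $K_p-K_p'$ to the standard basis. ∎

## 4. Three calculations

Let $m$ have order $n$ modulo $p$. Put $\zeta=\operatorname{diag}(\zeta_p,\zeta_p^m,\dots,\zeta_p^{m^{n-1}})$. Let $j$ be the $n\times n$ matrix with ones on the superdiagonal, $t$ in the lower left corner, and zeros elsewhere. Then

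$$j\zeta=\zeta^mj,\qquad j^n=t.$$

A nonabelian representation $\rho$ sending meridians to matrices $\zeta^cj$ is induced from a nonzero character $\chi:H_1(\Sigma_n(K))\to\mathbb Z_p$. This character is an eigenvector of the deck transformation, and we say it has *type* $m$.

The $\rho$-twisted first homology of the exterior has order $\Delta_{K,\chi}$. For a deficiency-one presentation, the Fox matrix with one meridian's column deleted has determinant $\doteq(t-1)\Delta_{K,\chi}$ [KL1, HKL].

We write Fox rows as linear equations using $u_{gh}=u_g+\rho(g)u_h$. Deleting the column of $a$ means setting $u_a=0$. A braid generator acts on adjacent meridians by $(x,y)\mapsto(xyx^{-1},x)$.

For $(n,p)=(2,3)$ we write $\omega=\zeta$ and $\bar\omega=\omega^{-1}$. For $\alpha,\beta\in\mathbb Q(t)[\omega]$, with the bar fixing $t$,

$$\det(\alpha+\beta j)=\alpha\bar\alpha-t\beta\bar\beta .\tag{2}$$

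The knots $8_{21}$ and $9_{40}$ have determinants 15 and 75. So each has just two characters of order three, and these are exchanged by the deck transformation.

**Lemma 5.** *For $8_{21}$ and $\chi$ of order three, $\Delta_{K,\chi}\doteq(t-1)(t+1)^2$.*

*Proof.* The knot is the closure of $\sigma_1^3\sigma_2\sigma_1^{-2}\sigma_2^2$. Omitting the redundant relation $ce=bc$, its Wirtinger relations are

$$ab=xa=yx=zy,\qquad yc=dy,\qquad zd=da=ae,\qquad ey=ce.$$

The representation is $a,z,d,e\mapsto j$; $\ b,y\mapsto\omega j$; $\ x,c\mapsto\bar\omega j$. Set $u_a=0$ and $w=ju_b$. Five of the relations give

$$u_x=w,\quad u_y=(1-\omega j)w,\quad u_z=(1+\bar\omega t-j)w,$$
$$u_d=ju_e,\quad \omega ju_c=ju_e+(j-1)u_y .$$

These eliminations have unit pivots. There remain $zd=da$ and $ey=ce$. Up to units, their matrix in $(u_e,w)$ is

$$\begin{pmatrix}j-t&-(1+\bar\omega t-j)\\(\omega-1)j-\bar\omega t&(1-t)(1+\bar\omega j)\end{pmatrix}.$$

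Using $(j-t)^{-1}=(j+t)/(t-t^2)$, the Schur complement of the upper left entry is

$$\frac{1+t}{1-t}\,\big(t+\omega(1-t)+\bar\omega tj\big).$$

By (2), its determinant is $(1+t)^2(1-t)$, while $\det(j-t)=t(t-1)$. Dividing the product by $t-1$ gives the result. ∎

**Lemma 6.** *For $9_{40}$ and $\chi$ of order three, $t^2-10t+1$ has odd multiplicity in $\Delta_{K,\chi}$.*

*Proof.* We use the period of the knot, in the spirit of [HLN]. The knot is the closure of $(\sigma_1\sigma_3\sigma_2^{-1})^3$. Its Wirtinger relations, for $k\in\mathbb Z_3$, are

$$a_{k+1}a_k=a_kb_k,\qquad a_{k-1}b_k=b_kc_k,\qquad b_{k+1}c_k=c_kc_{k-1}.$$

The representation is $a_k\mapsto\omega^kj$ and $b_k,c_k\mapsto\omega^{k-1}j$. The full Fox matrix presents a module whose torsion submodule has order $\Delta_{K,\chi}$.

Increasing $k$ by one conjugates the representation by $\bar\omega$. Multiply the rows of index $k$ on the left by $\omega^k$, and the columns of index $k$ on the right by $\bar\omega^k$. The matrix becomes block circulant. Over $\mathbb C[t^{\pm1}]$ it is therefore equivalent to $\bigoplus_{z^3=1}A(z)$, where $z$ is a scalar and

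$$A(z)=\begin{pmatrix}z\bar\omega-1+\omega j&-j&0\\ z^{-1}\omega&\bar\omega j-1&-\bar\omega j\\0&z\bar\omega&j-1-z^{-1}\omega j\end{pmatrix}.$$

Complex conjugation of coefficients sends $A(z)$ to $jA(\bar z)j^{-1}$. So the two summands with $z\ne1$ contribute equal multiplicities at every real root.

For $z=1$, put $\theta=\omega-\bar\omega$. Direct multiplication gives

$$A(1)\begin{pmatrix}j\\ \omega-1+\bar\omega j\\ 2(\omega-1)+(\bar\omega-\theta t^{-1})j\end{pmatrix}=\begin{pmatrix}0\\0\\ 6+\theta(t+1)+\big({-6}+\theta(1+t^{-1})\big)j\end{pmatrix}.$$

Since $j$ and $\bar\omega j$ are units, (2) yields

$$\det A(1)\doteq36+3(t+1)^2-t\big(36+3(1+t^{-1})^2\big)=3t^{-1}(t-1)(t^2-10t+1).$$

The roots of $t^2-10t+1$ are real, so its total multiplicity is odd. ∎

The knot $9_{32}$ has Alexander polynomial $t^6-6t^5+14t^4-17t^3+14t^2-6t+1$. This vanishes modulo 5 at $2$ and $3$, and $|H_1(\Sigma_4)|=59\cdot5^2$. So the 5-part of $H_1(\Sigma_4)$ is $\mathbb Z_5^2$, with one line of characters of each type $m=2,3$. The deck group permutes the nonzero characters in each line transitively. Write their twisted polynomial as $(t-1)D_m(t)$.

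**Lemma 7.** *Up to units, $D_2$ and $D_3$ are monic palindromic integer quartics. The product $D_2D_3$ is not a norm over $\mathbb Q(\zeta_5)$.*

*Proof.* The knot is the closure of $\sigma_1^2\sigma_2^{-1}\sigma_1\sigma_2^{-1}\sigma_1\sigma_3\sigma_2^{-1}\sigma_3$. As one moves along the braid, let $a_i$, $b_i$ and $c_i$ be the successive values of the product of the first one, two and three meridians. The group is generated by $a_0,\dots,a_3$, with

$$b_0=a_1a_0,\quad b_1=a_3a_2,\quad b_2=a_0a_3,\quad c_0=b_0a_2^{-1}b_1,\quad c_1=b_2a_0^{-1}b_0 .$$

The relations are

$$b_0=a_2a_1,\qquad c_0=b_1a_3^{-1}b_2,\qquad c_1b_2^{-1}c_0=c_0b_0^{-1}c_1 .$$

The representation sends $(a_0,a_1,a_2,a_3)$ to $(\zeta j,j,\zeta^2j,j)$ for $m=2$, and to $(\zeta j,j,\zeta^3j,\zeta j)$ for $m=3$.

Set $u_{a_1}=0$, $X=u_{a_0}$ and $Y=u_{a_3}$. The first relation gives $u_{a_2}=jX$. The other two become $P_iX+Q_iY=0$, with the following coefficients.

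| | $m=2$ | $m=3$ |
|---|---|---|
| $P_1$ | $(1-\zeta^4)j-(1+\zeta^3)j^2+\zeta^3j^3$ | $(1-\zeta^2)j-(\zeta+\zeta^4)j^2+\zeta^2j^3$ |
| $Q_1$ | $-1+(\zeta^3+\zeta^4)j-\zeta j^2$ | $-1+(\zeta^2+\zeta^4)j-j^2$ |
| $P_2$ | $1+\zeta^3j+(\zeta+\zeta^4)j^3+\zeta^2j^4$ | $1-(2+\zeta+\zeta^3)j+(\zeta^3-\zeta^2)j^2+(\zeta+\zeta^4)j^3+\zeta^4j^4$ |
| $Q_2$ | $(\zeta-\zeta^3)j+(\zeta^2-\zeta^3-\zeta^4)j^2$ | $(\zeta-\zeta^4)j+(1-\zeta-\zeta^3)j^2$ |

In coordinates, these equations are recurrences for $X_k,Y_k$, where $X_{k+4}=tX_k$ and $Y_{k+4}=tY_k$. At step $k$, replace $\zeta$ by $\zeta_5^{m^k}$, $j^iX$ by $X_{k+i}$, and $j^iY$ by $Y_{k+i}$.

The recurrences can be solved in both directions over $\mathbb Z[\zeta_5]$. So the presented module has $\mathbb Q(\zeta_5)$-basis $X_0,X_1,X_2,X_3,Y_0,Y_1$. Let the rows of $S_m$ express $X_4,X_5,X_6,X_7,Y_4,Y_5$ in this basis. Then $\det(t-S_m)=(t-1)^2D_m$.

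The matrix $S_m$ is the product of the four Galois conjugates of the one-step matrix, and the Galois group permutes these factors cyclically. Hence $D_m\in\mathbb Z[t]$. Also $D_m(0)=\det S_m$ is a field norm from $\mathbb Q(\zeta_5)$, so it is positive. By the symmetry in (F4),

$$D_m=t^4-\alpha t^3+\beta t^2-\alpha t+1,\qquad \alpha=\operatorname{tr}S_m-2,\quad 2\beta=\alpha^2-\operatorname{tr}S_m^2+2 .$$

Reduce by $\mathbb Z[\zeta_5]\to\mathbb F_{11}$, $\zeta_5\mapsto3$. Four steps of the recurrences give

$$S_2\equiv\begin{pmatrix}6&8&0&9&0&10\\3&1&4&1&0&0\\4&4&10&8&1&6\\9&0&5&1&7&7\\6&8&1&5&5&2\\8&3&9&8&4&7\end{pmatrix},\qquad S_3\equiv\begin{pmatrix}8&5&8&3&1&1\\4&7&10&4&1&9\\2&7&1&0&8&10\\5&4&4&10&6&8\\2&9&0&7&4&2\\10&0&1&5&5&2\end{pmatrix}.$$

The pairs $(\operatorname{tr}S_m,\operatorname{tr}S_m^2)$ are $(8,1)$ and $(10,6)$. So modulo 11,

$$D_2\equiv(t^2+1)(t^2-6t+1),\qquad D_3\equiv t^4+3t^3+8t^2+3t+1 .$$

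Both quadratics are irreducible, neither divides $D_3$, and $D_3(1)\not\equiv0$. Thus $D_2$, $D_3$ and $t-1$ are pairwise coprime.

Suppose $D_2D_3$ is a norm. Then so is $D_2$. Write $D_2=g\,\bar g^{*}$, where $g\in\mathbb Z[\zeta_5][t]$ is a monic quadratic and $*$ denotes the monic polynomial with inverted roots.

The reduction of $g$ is one of the two palindromic quadratics above. So $g$ and $g^*$ are factors of $D_2$ with the same reduction. Since $D_2$ is squarefree modulo 11, they are equal, and $g=t^2-xt+1$ for some $x$.

Then $D_2=(t^2-xt+1)(t^2-\bar xt+1)$ with $x\ne\bar x$, and $x+\bar x$ and $x\bar x$ are rational. So $\mathbb Q(x)$ is an imaginary quadratic subfield of $\mathbb Q(\zeta_5)$. This is impossible, since the only quadratic subfield is $\mathbb Q(\sqrt5)$. ∎

## 5. The classification

**Proposition 8.** *The knots $3_1,7_4,8_{21},9_2,9_{23},9_{40}$ are linearly independent in $\mathcal C^{\rm top}$.*

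*Proof.* Take $n=2$ and $p=3$, and consider

$$g_\pm=t-\zeta_3^{\pm1},\quad g_1=16t^2-17t+16,\quad g_2=t^2-7t+1,\quad g_3=t^2-10t+1.$$

These are self-conjugate up to units. They are irreducible over $\mathbb Q(\sqrt{-3})$, since the quadratics have discriminants $-735$, $45$ and $96$. So each has even multiplicity in every norm.

For $x$ with $3x=0$, let $\delta(K,x)$ be the set of those among these five polynomials that have odd multiplicity in $\Delta_{K,x}\Delta_{K,0}$. Then $\delta(K,0)=\emptyset$, and connected sum corresponds to symmetric difference.

For $x$ of order three we have the following table.

| $K$ | $\Delta_K$ | $H$ | $\Delta_{K,0}$ | $\delta(K,x)$ |
|---|---|---|---|---|
| $3_1$ | $t^2-t+1$ | $\mathbb Z_3$ | $g_+g_-$ | $\{g_+,g_-\}$ |
| $7_4,\ 9_2$ | $4t^2-7t+4$ | $\mathbb Z_3$ | $g_1$ | $\{g_1\}$ |
| $8_{21}$ | $(t^2-t+1)(t^2-3t+1)$ | $\mathbb Z_3$ | $g_+g_-g_2$ | $\{g_+,g_-,g_2\}$ |
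| $9_{40}$ | $(t^2-t+1)(t^2-3t+1)^2$ | $\mathbb Z_3$ | $g_+g_-g_2^2$ | contains $g_3$ |
| $9_{23}$ | $(t^2-t+1)(4t^2-7t+4)$ | $\mathbb Z_9$ | $g_+g_-g_1$ | nonempty |

The knots in the first two rows have genus one, so $\Delta_{K,x}\doteq t-1$ by (F4). The next two rows follow from Lemmas 5 and 6. The knot $9_{23}$ is two-bridge, so $H$ is cyclic. It has genus two, so $\Delta_{K,x}$ has degree at most three and is not divisible by $g_+g_-g_1$. The table also holds for $-K$, which has the same group and meridian as $K$.

Suppose a nontrivial linear combination is slice. Write it as a connected sum in which each of the six knots occurs with only one sign. Let $M$ be the 3-part of the metabolizer given by (F2). Both $f$ and $\delta$ vanish on it, wherever they are defined.

Each summand contributes one cyclic block. The group $M$ meets a block $\mathbb Z_3$ trivially, because that block has no nonzero isotropic element. It meets a block $\mathbb Z_9$ trivially, because the elements of order three there have $\delta\neq\emptyset$.

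So Theorem 2 pairs off the summands. Paired summands have anti-isometric linking forms. They also have equal sets $\delta$, because $M$ contains the graph of the isomorphism.

Since $-1$ is not a square modulo 3, no summand is paired with a copy of itself. Different rows of the table differ in $H$ or in $\delta$. Hence every pair consists of a copy of $\pm7_4$ and a copy of $\pm9_2$.

Choose the mirror images of $7_4$ and $9_2$ whose symmetrized Seifert matrices are

$$Q=\begin{pmatrix}4&1\\1&4\end{pmatrix},\qquad Q'=\begin{pmatrix}2&1\\1&8\end{pmatrix}.$$

Both have signature 2, so the relation is a multiple of $7_4-9_2$. Put $v=(1,-1)^T$ and $v'=(1,1)^T$. Up to a common sign, generators of the two 3-parts have self-linking $v^TQv/9=2/3$ and $v'^TQ'v'/9\equiv1/3$.

Thus $7_4$ and $-9_2$ have isometric forms on $\mathbb Z_3$. These forms are then not anti-isometric, so these summands cannot be paired either. This is a contradiction. ∎

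The next statement is reported in [CKL]. We prove it so that Theorem A does not depend on [Co]. The use of eigenspaces to distinguish a knot from its reverse follows [KL2].

**Proposition 9.** *The class $9_{32}-9_{32}^r$ has infinite order in $\mathcal C^{\rm top}$.*

*Proof.* Let $K=9_{32}$ and $K'=-K^r$, and take $n=4$ and $p=5$. The knot $K'$ has the group of $K$ with the meridian inverted. So its characters of types 2 and 3 have polynomials $(t-1)D_3$ and $(t-1)D_2$, respectively.

For both knots, the trivial character gives

$$\Delta_0\doteq h(t+t^{-1}),\qquad h(s)=s^3-24s^2+965s-367 .$$

The cubic $h$ has positive derivative and a root in $(0,1)$, so it is irreducible. Hence $\Delta_0$ has a simple root $\xi$ on the unit circle, of degree six over $\mathbb Q$. It is not a root of $D_2D_3$.

For a knot $J$, let $\gamma(J,\chi)\in\mathbb Z[1/5]$ be half the jump at $\xi$ of the signature function of $\tau(J,\chi)-\tau(J,0)$. Diagonalizing a Hermitian form shows that its half-jump is congruent modulo 2 to the order of its discriminant at $\xi$.

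By (F3), $\gamma$ is therefore odd on every nonzero character of type 2 or 3 of $K$ or $K'$. For each knot and each type it is constant on the nonzero characters, by deck invariance.

Suppose $aK\#aK'$ is slice, with $a>0$. The $\mathbb Z_5$-characters vanishing on the metabolizer of (F2) form a $2a$-dimensional space. It splits by type as $C_2\oplus C_3$, with $C_m\subset\mathbb F_5^a\oplus\mathbb F_5^a$. The first factor comes from the copies of $K$, and the second from the copies of $K'$.

A nonzero vector supported in the second factor has $\gamma\ne0$, so it is not in $C_m$. Thus each $C_m$ injects into the first factor. By dimension, both injections are isomorphisms.

Choose $\chi\in C_2$ with exactly one nonzero coordinate in the first factor, and let it have $w$ nonzero coordinates in the second. Since $\gamma(\chi)=0$, the number $w$ is odd. By (F1) and (F2), $D_2D_3^{\,w}\Delta_0^{\,2a-1-w}$ is a norm. Squares of self-conjugate polynomials are norms, so $D_2D_3$ is a norm. This contradicts Lemma 7. ∎

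**Proof of Theorem A.** Suppose $Z+a(9_{32}-9_{32}^r)=0$, where $Z$ is a combination of the six knots in Proposition 8. These six knots are reversible, and reversal is an automorphism of $\mathcal C^{\rm top}$. Reversing the relation and subtracting gives $2a(9_{32}-9_{32}^r)=0$. So $a=0$ by Proposition 9, and the coefficients of $Z$ vanish by Proposition 8.

Now suppose $\sum a_iJ_i=0$. Doubling the relation removes the amphichiral knots $4_1$ and $8_{18}$. The coefficients of $7_4$, $8_{21}$, $9_{23}$, $9_{32}-9_{32}^r$ and $9_{40}$ are then $\pm2a_1,\dots,\pm2a_5$. Hence every $a_i$ is zero. ∎

**Proof of Theorem B.** We have

$$R\subset\ker(\mathcal F\to\mathcal C)\subset\ker(\mathcal F\to\mathcal C^{\rm top}).$$

Collins's reduction and Theorem A show that the last group is contained in $R$. ∎
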